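\documentclass[10pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}

\title[ ]{Long-range almost Mathieu operators with completely resonant phases}
\author{Claude}
\date{Autonomous unpublished manuscript}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\LE}{\mathcal{L}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\begin{abstract}
Let $\alpha$ be irrational with convergents $p_n/q_n$, and let $\beta(\alpha)=\limsup(\ln q_{n+1})/q_n$. For an arbitrary real analytic function $v$, consider the operator
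$(Lu)(n)=\sum_l\hat v(n-l)u(l)+2\cos2\pi(\theta+n\alpha)u(n)$.
Let $\gamma(E)/2\pi$ be the subcritical radius of the dual Schr\"odinger cocycle, so that $\gamma=\ln|\lambda|$ for the almost Mathieu operator. For $2\theta\in\alpha\Z+\Z$ we prove Anderson localization and exponential dynamical localization in the regime $\gamma(E)>2\beta(\alpha)$. At type I energies we show that this threshold and the decay rate $\gamma(E)-2\beta(\alpha)$ are exact. For every other phase we prove localization when $\gamma(E)$ exceeds the resonance pressure of $(\alpha,\theta)$. These thresholds were previously known for nearest-neighbor hopping.
\end{abstract}
\maketitle

\section{Introduction}

Let $v$ be a real analytic function on $\T=\R/\Z$. The long-range almost Mathieu operator acts on $\ell^2(\Z)$ by
\begin{equation*}
(L_{v,\alpha,\theta}u)(n)=\sum_{l\in\Z}\hat v(n-l)u(l)+2\cos2\pi(\theta+n\alpha)u(n).
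\end{equation*}
Here $v$ is the hopping, $\theta$ is the phase, and the frequency $\alpha$ is always irrational. This operator is the Aubry dual of the quasi-periodic Schr\"odinger operator with potential $v$. If $v(x)=2\lambda^{-1}\cos2\pi x$, then $\lambda L_{v,\alpha,\theta}$ is the almost Mathieu operator (AMO) with coupling $\lambda$.

The phases with $2\theta\in\alpha\Z+\Z$ are called completely resonant. On the dual side they describe the edges of spectral gaps \cite{puig,aj10}. Let $p_n/q_n$ be the convergents of $\alpha$ and put
\begin{equation*}
\beta=\beta(\alpha)=\limsup_{n\to\infty}\frac{\ln q_{n+1}}{q_n}.
\end{equation*}
Avila and Jitomirskaya \cite{aj09} conjectured that the AMO with a completely resonant phase is localized for $\ln|\lambda|>2\beta$. Diophantine frequencies were treated in \cite{jks}. Localization was proved for $\ln|\lambda|>7\beta$ by Liu and Yuan \cite{lyjfa}, and for $\ln|\lambda|>3\beta$, with decay rate $\ln|\lambda|-3\beta$, by Liu \cite{liu20}. Liu then reached $2\beta$ \cite{liu25}, and recently excluded eigenvalues for $0<\ln|\lambda|<2\beta$ \cite{liu26}.

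Much less is known for other hoppings. Localization estimates for small $v$ were obtained in \cite{bj,aj10} for Diophantine $\alpha$. They were extended to $0<\beta<\infty$ in \cite{lyjfg,ls}, for small $v$ analytic in a strip whose width is a large multiple of $\beta$. See \cite{ge,gyz} for further results with $\beta=0$. In this paper we obtain the constant $2$ for every analytic hopping, with no smallness assumption, and we strengthen the conclusion to dynamical localization.

The role of $\ln|\lambda|$ is taken by a quantity from Avila's global theory \cite{global}. Let
\begin{equation*}
A(x)=\begin{pmatrix}E-v(x)&-1\\1&0\end{pmatrix},\qquad A_j(x)=A(x+(j-1)\alpha)\cdots A(x),
\end{equation*}
and $\LE(E,y)=\lim_j\frac1j\int_\T\ln\|A_j(x+iy)\|\,dx$. For $E\in\R$ define
\begin{equation*}
\gamma(E)=\sup\{2\pi h:\ v\text{ is holomorphic in }|\im z|<h\text{ and }\LE(E,y)=0\text{ for }|y|<h\},
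\end{equation*}
where $h=0$ is allowed. Thus $\gamma(E)>0$ means that $E$ is subcritical. Following \cite{gjy}, we say that a subcritical $E$ is of \emph{type I} if, for some $h>\gamma(E)/2\pi$, the function $v$ is holomorphic in $|\im z|<h$ and
\begin{equation}\label{typeI}
\LE(E,y)=\max\{0,2\pi|y|-\gamma(E)\}\qquad\text{for }|y|<h.
\end{equation}
Anderson localization on a set of energies means that the spectral measures are pure point on this set and the eigenfunctions decay exponentially.

\begin{theorem}\label{main}
Let $v$ be real analytic, $\alpha\in\R\setminus\mathbb Q$, $2\theta\in\alpha\Z+\Z$ and $L=L_{v,\alpha,\theta}$.
\begin{enumerate}
\item $L$ satisfies Anderson localization on $\{E:\gamma(E)>2\beta\}$. For such $E$, every polynomially bounded solution of $Lu=Eu$ obeys
\begin{equation}\label{rate}
\limsup_{|n|\to\infty}\frac{\ln|u(n)|}{|n|}\le-(\gamma(E)-2\beta).
\end{equation}
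\item For every compact $K\subset\{E:\gamma(E)>2\beta\}$ there are $c,C>0$ such that
\begin{equation*}
\sup_{t\in\R}|\langle\delta_y,e^{-itL}\mathbf 1_K(L)\delta_x\rangle|\le Ce^{|x|-c|y|}\qquad\text{for all }x,y\in\Z.
\end{equation*}
\item Let $E$ be of type I. If $Lu=Eu$, $u\ne0$ and $u(n)\to0$ as $|n|\to\infty$, then $\gamma(E)\ge2\beta$ and equality holds in \eqref{rate}. The spectrum of $L$ is purely singular continuous on the set of type I energies with $\gamma(E)<2\beta$.
\end{enumerate}
\end{theorem}

\begin{remark}
(a) For the AMO with $|\lambda|>1$, every energy in the spectrum is of type I, with $\gamma=\ln|\lambda|$ \cite{global}. So Theorem \ref{main} contains the AMO results of \cite{liu20,liu25,liu26}. To our knowledge part (2) is new even in this case; compare \cite{jk}, which treats phase averages for Diophantine $\alpha$.

(b) Part (3) fails without the type I assumption. Take $v=2\lambda^{-1}\cos4\pi x$ and $\theta=0$. Then $\gamma=\frac12\ln|\lambda|$, and $\lambda L$ is a direct sum of two completely resonant AMOs with frequency $2\alpha$. If all $q_n$ are odd, then $\beta(2\alpha)=\beta(\alpha)$, and localization holds already for $\gamma>\beta(\alpha)$.
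\end{remark}

The proof of part (1) works for every phase. For $\theta=0$ and for $2\theta\notin\alpha\Z+\Z$, let
\begin{equation*}
R(\alpha,\theta)=\max_{\pm}\limsup_{n\to\infty}\frac{-1}{n}\sum_{j=1}^n\ln\big|4\sin(\pi j\alpha)\sin\pi(2\theta\pm j\alpha)\big|.
\end{equation*}
One has $R(\alpha,0)=2\beta$, and we put $R(\alpha,\theta)=2\beta$ for all completely resonant $\theta$. This is the resonance pressure of Jitomirskaya--Liu \cite{jl26}, called the cumulative resonance exponent by He--Wang--You \cite{hwy}. These two papers prove that the supercritical AMO passes from singular continuous to pure point spectrum at $\ln|\lambda|=R(\alpha,\theta)$. The cases with one kind of resonance go back to \cite{ayz,jl18,jl24}.

\begin{theorem}\label{allphases}
Let $v$ be real analytic, $\alpha\in\R\setminus\mathbb Q$ and $\theta\in\R$. Then $L_{v,\alpha,\theta}$ satisfies Anderson localization on $\{E:\gamma(E)>R(\alpha,\theta)\}$. For such $E$, every polynomially bounded solution of $L_{v,\alpha,\theta}u=Eu$ obeys
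\begin{equation*}
\limsup_{|n|\to\infty}\frac{\ln|u(n)|}{|n|}\le-(\gamma(E)-R(\alpha,\theta)).
\end{equation*}
\end{theorem}

By \cite{jl26,hwy}, there is no pair $(\alpha,\theta)$ for which a positive threshold smaller than $R(\alpha,\theta)$ would do for all $v$. We do not prove the analogues of parts (2) and (3) of Theorem \ref{main} for the other phases, and we do not determine the best constant $c$ in part (2).

Let us describe the approach. The sharp proofs for the AMO write a Green's function as a quotient of entries of $2\times2$ transfer matrices. No such formula is available for a general hopping, and we proceed in two stages instead.

First we conjugate $A$ close to a constant in the full subcritical strip. We use the Lagrange interpolation method of Jitomirskaya \cite{j99} and, as in \cite{aj10,ge}, we build the conjugacy from a truncated solution. This stage is a quantitative form of almost reducibility \cite{arac}. The bound on minors that it needs is proved by a Toeplitz determinant argument in the spirit of Widom \cite{widom}.

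Then we remove the resonant sites by Schur complements, as is usual in multiscale analysis, in the order of their \emph{strength}. The main point is that the effective hopping between two surviving sites is at most $e^{-\gamma|x-y|}$ times the inverse small divisors lying between them, each counted once. Seen from a surviving site, these divisors are comparable to the ones defining $R(\alpha,\theta)$. No discussion of the mutual positions of frequency and phase resonances is needed.

For part (3) we use traces at rational approximants, as in \cite{arac}. The factor $2$ comes from a symmetric second difference, as in \cite{liu26}, here taken on the dual side. One step is a quantitative statement that type I gaps do not collapse; results of this kind appear in \cite{gjy,gedry}.

\section{Some notations and known facts}

We write $\e(t)=e^{2\pi it}$ and $\|t\|={\rm dist}(t,\Z)$. Norms of vectors and of $2\times2$ matrices are denoted by $|\cdot|$. For a function $f$ on $\T$ let $\|f\|_\gamma=\sum_n|\hat f(n)|e^{\gamma|n|}$. This norm is submultiplicative. We denote by $(x,y)$ the set of integers strictly between $x$ and $y$, in either order, and put $(0,n]=(0,n)\cup\{n\}$. Positive constants $c,C$ may change from line to line. If $p/q=p_n/q_n$, then
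\begin{equation}\label{cf}
\|j\alpha\|\ge\frac1{2q}\ \text{ for }0<|j|<q,\qquad \frac1{2q_{n+1}}\le|q\alpha-p|\le\frac1{q_{n+1}}.
\end{equation}

By Shnol's theorem (see \cite{han} for long-range operators), the spectral measures of $L_{v,\alpha,\theta}$ are carried by the energies that admit a nonzero polynomially bounded solution. So localization follows from the decay of such solutions.

Let $L_{v,\alpha,\theta}u=Eu$, $z_n=\e(\theta+n\alpha)$ and $U(n)=(u(n),z_n^{-1}u(n))^T$. Then
\begin{equation}\label{U}
z_nU(n)=\sum_l\hat A(n-l)U(l).
\end{equation}
This is the Fourier form of the equation $A(x)\mathcal U(x)=\e(\theta)\mathcal U(x+\alpha)$ for the formal series $\mathcal U(x)=\sum U(n)\e(nx)$.

By unique ergodicity \cite{furman}, for all $y$ in the strip of analyticity and all $\varepsilon>0$,
\begin{equation}\label{upper}
\sup_x|A_j(x+iy)|\le Ce^{(\LE(E,y)+\varepsilon)j},\qquad j\ge0.
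\end{equation}
It is enough to check this at one large $j$. Hence the same bound holds for all nearby energies and all nearby frequencies, rational or not. By Cauchy's estimates, with the same uniformity,
\begin{equation}\label{sub}
\|A_j\|_{\gamma'}\le Ce^{\varepsilon j}\qquad\text{for }\gamma'<\gamma(E).
\end{equation}
We also use that the Lyapunov exponent of an analytic ${\rm SL}(2,\mathbb C)$ cocycle is continuous in the frequency at every irrational point \cite{ajs}.

\begin{lemma}\label{max}
Let $\kappa>0$, $S\subset\Z$, and $g:\Z\to[0,\infty)$ with $e^{-\kappa|n|}g(n)\to0$. Suppose $g(n)\le\frac12\sup_ye^{-\kappa|n-y|}g(y)$ for $n\notin S$. Then $g(n)\le\sup_{y\in S}e^{-\kappa|n-y|}g(y)$ for all $n$.
\end{lemma}
\begin{proof}
Assume $g\ne0$, and let $y$ maximize $e^{-\kappa|n-y|}g(y)$. If $y\notin S$, the triangle inequality shows that the maximum is at most half of itself.
\end{proof}

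The following facts are known, see \cite{jl26,hwy}.

\begin{lemma}\label{Rfacts}
We have $R\ge0$ and $R(\alpha,0)=2\beta$. Let $2\theta\notin\alpha\Z+\Z$. Then $R(\alpha,\theta+m\alpha)=R(\alpha,\theta)$ for $m\in\Z$, and if this number is finite, then $\|2\theta+j\alpha\|\ge ce^{-C|j|}$ for all $j$.
\end{lemma}
\begin{proof}
The function $\ln|2\sin\pi t|$ is upper semicontinuous with mean zero, so its Birkhoff sums are at most $o(n)$. This gives $R\ge0$ and, on separating the last factor, $R(\alpha,0)\ge2\beta$. For the opposite inequality use the identity of Hardy and Littlewood \cite{hl},
\begin{equation*}
\sum_{n\ge0}\frac{z^n}{\prod_{j=1}^n(1-\e(j\alpha))}=\exp\sum_{n\ge1}\frac{z^n}{n(1-\e(n\alpha))}.
\end{equation*}
Both sides solve $f(\e(\alpha)z)=(1-z)f(z)$, $f(0)=1$, and the right side converges for $|z|<e^{-\beta}$.

Every factor $|2\sin|$ is at most $2$. So the product of length $n$ for $\theta+m\alpha$ is at least a constant times the product of length $n+2|m|$ for $\theta$, which gives the shift invariance. For the same reason a product of length $n$ is at most $C^n\|2\theta\pm n\alpha\|$.
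\end{proof}

We now fix the setting for the first stage. Take $E_*\in\R$ and a finite $\gamma$ with $0<\gamma\le\gamma(E_*)$. Let $q\to\infty$ along a sequence of denominators of $\alpha$. The energy $E$, the phase $\theta$ and the solution $U$ of \eqref{U} may vary along the sequence, subject to
\begin{equation}\label{setting}
E\to E_*,\qquad|U(0)|=1,\qquad|U(n)|\le e^{o(q)+o(1)|n|}\ \text{ uniformly in }n.
\end{equation}
A fixed polynomially bounded solution with $|U(0)|=1$ is an example. We pass to subsequences freely, and all estimates are for large $q$.

\begin{definition}
A sequence $f$ of functions is \emph{tame} if $\|f\|_{\gamma'}\le e^{o(q)}$ for every $\gamma'<\gamma$. It is \emph{negligible} if for every $\gamma'<\gamma$ there is $c>0$ with $\|f\|_{\gamma'}\le e^{-cq}$. We write $f\equiv g$ if $f-g$ is negligible.
\end{definition}

Tame sequences form an algebra, in which the negligible ones are an ideal. The part of a tame sequence with frequencies $|n|\ge cq$ is negligible. By \eqref{sub}, $A_j$ is tame uniformly for $0\le j\le q$.

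Let $k$ minimize $\|2\theta-k\alpha\|$ over $|k|\le q/2$. By \eqref{cf},
\begin{equation}\label{others}
\|2\theta-j\alpha\|\ge\frac1{4q}\qquad\text{for }|j|<q/2,\ j\ne k.
\end{equation}
Along a subsequence we are in one of two cases:

(I) $|k|\ge cq$, or else $k=o(q)$ and $\|2\theta-k\alpha\|\ge e^{-o(q)}$;

(II) $k=o(q)$ and $\|2\theta-k\alpha\|\le e^{-cq}$.

\noindent Let $N=\lfloor c_0q\rfloor$, where $c_0\in(0,\frac1{20})$ is chosen so that either $k=o(q)$ or $|k|>10N$.

\begin{theorem}\label{frame}
In this setting, $|U(n)|\le e^{-\gamma|n|+o(q)}$ for $|n|\le3N/2$. Moreover, there are a matrix function $B$ on $\T$ with $B$ and $B^{-1}$ tame, a real negligible $F$, a real constant matrix $Q$ and $\theta'\in\R$ such that
\begin{equation}\label{conj}
B(x+\alpha)^{-1}A(x)B(x)=\e(\theta-\theta')(Q+F(x)).
\end{equation}
In case {\rm(I)}, $\theta'=\theta$ and $Q$ is a rotation with eigenvalues $\e(\pm\theta)$. In case {\rm(II)},
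\begin{equation*}
|\theta'|=\tfrac12\|2\theta-k\alpha\|,\qquad Q=\begin{pmatrix}1&\xi\\0&1\end{pmatrix},\quad|\xi|\le1,\qquad\det(Q+F)=1.
\end{equation*}
The sequence $w=\widehat{B^{-1}}*U$ satisfies $|w(0)|\ge e^{-o(q)}$, $|w(n)|\le e^{o(q)+o(1)|n|}$ and
\begin{equation}\label{w}
(\e(\theta'+n\alpha)-Q)w(n)=\sum_l\hat F(n-l)w(l).
\end{equation}
\end{theorem}

The proof is given in the Appendix.

\section{Proof of Theorem \ref{allphases}}

All the strong resonances are handled by the following theorem.

\begin{theorem}\label{crucial}
Suppose $\theta=0$ or $2\theta\notin\alpha\Z+\Z$, and let $0<\kappa<\gamma-R(\alpha,\theta)<\infty$. The following holds for all sufficiently small $\delta>0$. Let $Q$ be a real matrix with $|Q|\le2$ and eigenvalues $\e(\pm\theta)$, and let $F$ be real with $\|F\|_\gamma\le\delta$. Let $w$ solve \eqref{w} with $\theta'=\theta$, and assume $|w(0)|=1$ and $|w(n)|\le\delta^{-1/2}e^{\kappa|n|/2}$. Then $|w(n)|\le e^{-\kappa|n|}$ for all $n$.
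\end{theorem}

Let $\nu=2$ if $\theta=0$, and $\nu=1$ otherwise. Put
\begin{equation*}
d(t)=\min_\pm\|t\pm\theta\|,\qquad D(\vartheta)=\det(\e(\vartheta)-Q)=(\e(\vartheta)-\e(\theta))(\e(\vartheta)-\e(-\theta)).
\end{equation*}
Then $|D(\vartheta)|\ge c\,d(\re\vartheta)^\nu$ for $|\im\vartheta|\le1$, and $|D(t)|\le Cd(t)^\nu$ for real $t$. The numbers $|D(\theta+j\alpha)|$ are the factors in the definition of $R=R(\alpha,\theta)$.

Fix $\kappa<\kappa_1<\gamma-R$ and let $R_1=\gamma-\kappa_1>R$. We claim that there is $\eta\in(0,1)$ such that
\begin{equation}\label{capped}
\prod_{j\in(0,n],\ d(\theta+j\alpha)<\eta}\Big(\frac{200}{d(\theta+j\alpha)}\Big)^\nu\le e^{R_1|n|}\qquad\text{for all }n\ne0.
\end{equation}
Indeed, the logarithm of the left side is at most $\sum_{j\in(0,n]}(g_\eta-\ln|D|)(\theta+j\alpha)$, where $g_\eta=\ln|D|$ on $\{d\ge\eta\}$ and $g_\eta=C$ on $\{d<\eta\}$. The function $g_\eta$ is Riemann integrable, and $\int g_\eta\to0$ as $\eta\to0$. So \eqref{capped} holds for some $\eta$ and all large $|n|$. Decreasing $\eta$ does not increase the left side, and makes the product empty for the remaining $n$.

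Define
\begin{equation*}
\tau_s=10^{-s}\tau_0,\qquad\ell_s=\frac{\ln(1/\tau_s)}{R_1},\qquad\varepsilon_s=\sum_{|j|\ge\ell_s}e^{-(\kappa_1-\kappa)|j|},
\end{equation*}
where $\tau_0\le\eta/200$ is so small that $\sum_{s\ge1}\varepsilon_s\le1/2$. In the rest of the proof of Theorem \ref{crucial}, the constants $c,C$ depend only on $\alpha,\theta,\gamma,\kappa,\kappa_1,\tau_0$. They do not depend on $s$ or $\delta$.

For $\vartheta\in\mathbb C$ consider the block matrix
\begin{equation*}
H(x,y)=H(\vartheta)(x,y)=(\e(\vartheta+x\alpha)-Q)\mathbf 1_{x=y}-\hat F(x-y),
\end{equation*}
so that $H(\theta)w=0$. Replacing $\vartheta$ by $\vartheta+n\alpha$ translates $H$. Since $Q$ and $F$ are real,
\begin{equation}\label{reflect}
H(-\bar\vartheta)(-x,-y)=\overline{H(\vartheta)(x,y)}.
\end{equation}
For $\Lambda\subset\Z$, let $H_\Lambda=H_{\Lambda\Lambda}-H_{\Lambda\Lambda^c}(H_{\Lambda^c\Lambda^c})^{-1}H_{\Lambda^c\Lambda}$ be the Schur complement. Inverses are taken in the Banach algebra with norm $\sup_x\sum_y|M(x,y)|e^{\kappa|x-y|}$. This algebra acts on $w$, so $H_\Lambda(\theta)(w|_\Lambda)=0$ whenever $H_\Lambda(\theta)$ exists. Schur complements can be taken in stages.

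Given $\vartheta$, write $d_n=d(\re\vartheta+n\alpha)$. For $s\ge1$, we call $(\vartheta,\Lambda)$ \emph{$s$-admissible} if
\begin{equation*}
|\im\vartheta|\le\tau_s/2\qquad\text{and}\qquad\{n:d_n<\tau_s\}\subset\Lambda\subset\{n:d_n<\tau_{s-1}\}.
\end{equation*}
This notion is invariant under translations and under the reflection in \eqref{reflect}. Let $\mu_n=d_n^{-\nu}$ if $d_n<\tau_0$, and $\mu_n=1$ otherwise. For integers $x\ne y$ put
\begin{equation*}
\omega_\Lambda(x,y)=e^{-\gamma|x-y|}\prod_{n\in(x,y)\setminus\Lambda}\mu_n.
\end{equation*}

\begin{lemma}\label{gap}
Let $(\vartheta,\Lambda)$ be $s$-admissible, $x\ne y$ and $d_x,d_y<100\tau_s$. Then $|x-y|\ge\ell_s$ and $\omega_\Lambda(x,y)\le\tau_s^\nu e^{-\kappa_1|x-y|}$.
\end{lemma}
\begin{proof}
Choose $\sigma=\pm1$ with $d_x=\|\re\vartheta+x\alpha-\sigma\theta\|$. Since $d$ is even and $1$-Lipschitz, $d(\theta+\sigma(n-x)\alpha)\le d_n+d_x$. The right side is at most $101d_n$ for $n\notin\Lambda$, and is less than $200\tau_s$ for $n=y$. Applying \eqref{capped} to $\sigma(y-x)$, we get
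\begin{equation*}
\tau_s^{-\nu}\prod_{n\in(x,y)\setminus\Lambda}\mu_n\le e^{R_1|x-y|}.
\end{equation*}
Both statements follow.
\end{proof}

Let $\delta_s=2\delta\prod_{l=1}^s(1+\varepsilon_l)\le4\delta$. We will prove the following statement by induction.

\smallskip
\noindent$(\mathcal P_s)$ For every $s$-admissible $(\vartheta,\Lambda)$, the matrix $H_\Lambda$ exists and
\begin{equation}\label{off}
|H_\Lambda(x,y)|\le\delta_s\,\omega_\Lambda(x,y)\qquad\text{for }x\ne y\text{ in }\Lambda.
\end{equation}
If $s\ge2$ and $(\vartheta,\Lambda')$ is $(s-1)$-admissible, so that $\Lambda\subset\Lambda'$, then
\begin{equation}\label{diagchange}
|H_\Lambda(x,x)-H_{\Lambda'}(x,x)|\le\delta^{1/2}\varepsilon_s\tau_s^\nu\qquad\text{for }x\in\Lambda.
\end{equation}

For $s\le3$ we have $|(\e(\vartheta+n\alpha)-Q)^{-1}|\le C$ on $\Lambda^c$. A Neumann series in the norm with weight $e^{\gamma|x-y|}$ gives
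\begin{equation}\label{base}
|H_\Lambda(x,y)-(\e(\vartheta+x\alpha)-Q)\mathbf 1_{x=y}|\le2\delta e^{-\gamma|x-y|}.
\end{equation}
So $(\mathcal P_1)$, $(\mathcal P_2)$ and $(\mathcal P_3)$ hold for small $\delta$.

\begin{lemma}\label{diag}
Let $s\ge4$ and assume $(\mathcal P_l)$ for $l<s$. Let $(\vartheta,\Lambda')$ be $(s-1)$-admissible with $|\im\vartheta|\le\tau_s/2$. If $n\in\Lambda'$ and $d_n\ge\tau_s$, then $|H_{\Lambda'}(n,n)^{-1}|\le C\tau_s^{-\nu}$.
\end{lemma}
\begin{proof}
By \eqref{diagchange} and \eqref{base}, all diagonal blocks constructed so far are bounded by an absolute constant. So it suffices to show $|\det H_{\Lambda'}(n,n)|\ge c\tau_s^\nu$. By translation, reflection and periodicity, we may assume $n=0$ and $\tau_s\le|\re\vartheta-\theta|<\tau_{s-2}$. Then $|\vartheta-\theta|\le\tau_{s-3}/4$. Let
\begin{equation}\label{Lambdal}
\Lambda_l=\{x:d(\theta+x\alpha)<5\tau_l\}.
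\end{equation}
The pair $(\zeta,\Lambda_l)$ is $l$-admissible for all $\zeta$ in the disc $|\zeta-\theta|<\tau_l/2$. For $l<s$, the function $f_l(\zeta)=\det H_{\Lambda_l}(\zeta)(0,0)$ is therefore holomorphic in this disc, and there
\begin{equation*}
|f_1-D|\le C\delta,\qquad|f_l-f_{l-1}|\le C\delta^{1/2}\varepsilon_l\tau_l^\nu\quad(l\ge2).
\end{equation*}
Put $g=f_{s-3}-D$. Summing Cauchy's estimates over $l\le s-3$, we obtain
\begin{equation}\label{gder}
|g^{(\nu)}(\zeta)|\le C\delta^{1/2}\qquad\text{for }|\zeta-\theta|\le\tau_{s-3}/4.
\end{equation}
Next, row $0$ of the equation $H_{\Lambda_{s-3}}(\theta)w=0$, \eqref{off} and Lemma \ref{gap} give
\begin{equation*}
|H_{\Lambda_{s-3}}(\theta)(0,0)\,w(0)|\le4\delta\tau_{s-3}^\nu\sum_ye^{-\kappa_1|y|}|w(y)|\le C\delta^{1/2}\tau_s^\nu.
\end{equation*}
Since $|w(0)|=1$ and $D(\theta)=0$, it follows that $|g(\theta)|\le C\delta^{1/2}\tau_s^\nu$.

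If $\nu=1$, then \eqref{gder} yields $|f_{s-3}(\vartheta)|\ge|D(\vartheta)|-C\delta^{1/2}\tau_s\ge c\tau_s$.

If $\nu=2$, then $\theta=0$ and $\Lambda_l=-\Lambda_l$. By \eqref{reflect}, $g(-\bar\zeta)=\overline{g(\zeta)}$, so $g'(0)$ is purely imaginary. We have $D(\vartheta)=-4\pi^2\vartheta^2+O(\vartheta^3)$ and $|\vartheta|\le2|\re\vartheta|\le2\tau_2$. Hence
\begin{equation*}
|D(\vartheta)+g'(0)\vartheta|\ge|\vartheta|\,|\re(D(\vartheta)/\vartheta)|\ge\tau_s^2,
\end{equation*}
and \eqref{gder} yields $|f_{s-3}(\vartheta)|\ge\tau_s^2/2$.

Finally, apply \eqref{diagchange} twice, through any set that is $(s-2)$-admissible for $\vartheta$. This gives $|\det H_{\Lambda'}(0,0)-f_{s-3}(\vartheta)|\le C\delta^{1/2}\tau_s^\nu$.
\end{proof}

\begin{lemma}\label{step}
$(\mathcal P_s)$ holds for all $s$.
\end{lemma}
\begin{proof}
Let $s\ge4$ and assume $(\mathcal P_l)$ for $l<s$. Let $(\vartheta,\Lambda)$ be $s$-admissible and let $(\vartheta,\Lambda')$ be any $(s-1)$-admissible pair. Write $H'=H_{\Lambda'}$ and $X=\Lambda'\setminus\Lambda$. For $n\in X$ we have $\tau_s\le d_n<100\tau_s$. So $2\le\mu_n\le\tau_s^{-\nu}$, and $|H'(n,n)^{-1}|\le C\mu_n$ by Lemma \ref{diag}. Since $\omega_{\Lambda'}\le\omega_\Lambda$, Lemma \ref{gap} gives
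\begin{equation}\label{rowsum}
\sum_{y\in\Lambda'\setminus\{x\}}|H'(x,y)|e^{\kappa|x-y|}\le4\delta\varepsilon_s\tau_s^\nu\qquad(x\in\Lambda').
\end{equation}
Thus $H'_{XX}$ is invertible by a Neumann series, $H_\Lambda$ exists, and
\begin{multline}\label{paths}
H_\Lambda(x,y)=H'(x,y)\\
+\sum_{r\ge1}(-1)^r\sum H'(x,n_1)H'(n_1,n_1)^{-1}H'(n_1,n_2)\cdots H'(n_r,n_r)^{-1}H'(n_r,y).
\end{multline}
The inner sum is over $n_1,\dots,n_r\in X$ with $n_l\ne n_{l+1}$. By \eqref{rowsum}, the double sum is at most $C\delta^2\varepsilon_s\tau_s^\nu$. This proves \eqref{diagchange}.

For $x\in\Lambda'$ and $y\in\Lambda$ with $x\ne y$, let $\chi=1$ if $X$ meets $(x,y)$, and $\chi=0$ otherwise. We claim that
\begin{equation}\label{conv}
\sum_{n\in X\setminus\{x\}}\omega_{\Lambda'}(x,n)\,\mu_n\,\omega_\Lambda(n,y)\le(2\chi+\varepsilon_s)\,\omega_\Lambda(x,y).
\end{equation}
If $n\in(x,y)$, the term equals $\omega_\Lambda(x,y)\prod_{l\in X\cap(x,n)}\mu_l^{-1}$. Since $\mu_l\ge2$, these terms add up to at most $2\chi\omega_\Lambda(x,y)$. If $x\in(n,y)$, then $\omega_\Lambda(n,y)\le\omega_\Lambda(n,x)\tau_s^{-\nu}\omega_\Lambda(x,y)$. By Lemma \ref{gap}, the term is then at most
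\begin{equation*}
(\tau_s^{-\nu}\omega_\Lambda(x,n))^2\omega_\Lambda(x,y)\le e^{-2\kappa_1|n-x|}\omega_\Lambda(x,y).
\end{equation*}
If $y\in(x,n)$, then $\omega_{\Lambda'}(x,n)\le\omega_\Lambda(x,y)\omega_\Lambda(y,n)$, and the term is at most $e^{-2\kappa_1|n-y|}\omega_\Lambda(x,y)$. All these distances are at least $\ell_s$, so \eqref{conv} follows.

Now let $x\ne y$ in $\Lambda$. In \eqref{paths}, use $|H'(n_r,y)|\le\delta_{s-1}\omega_\Lambda(n_r,y)$ and sum over $n_r,\dots,n_1$ in this order by means of \eqref{conv}. The terms of order $r$ contribute at most $\delta_{s-1}(C\delta)^r(2\chi+\varepsilon_s)\omega_\Lambda(x,y)$. Also $\omega_{\Lambda'}(x,y)\le(1-\chi/2)\omega_\Lambda(x,y)$. For small $\delta$ we conclude that
\begin{equation*}
|H_\Lambda(x,y)|\le\delta_{s-1}\Big(1-\frac\chi2+\frac{2\chi+\varepsilon_s}4\Big)\omega_\Lambda(x,y)\le\delta_s\omega_\Lambda(x,y).\qedhere
\end{equation*}
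\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{crucial}]
Take $\vartheta=\theta$. The sets \eqref{Lambdal} decrease to $\{0\}$. Let $n\ne0$. If $n\in\Lambda_{s-1}\setminus\Lambda_s$ with $s\ge4$, apply \eqref{off} and Lemmas \ref{gap} and \ref{diag} to row $n$ of $H_{\Lambda_{s-1}}w=0$. If $n\notin\Lambda_3$, use \eqref{w} itself. In both cases
\begin{equation*}
|w(n)|\le C\delta\sum_ye^{-\kappa_1|n-y|}|w(y)|\le\tfrac12\sup_ye^{-\kappa|n-y|}|w(y)|.
\end{equation*}
Now apply Lemma \ref{max} with $S=\{0\}$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{allphases}]
Let $u\ne0$ be a polynomially bounded solution, and let $0<\kappa<\gamma(E)-R$. By Lemma \ref{Rfacts}, we may shift and normalize so that $|U(0)|=1$. Choose finite $\gamma',\gamma$ with $R+\kappa<\gamma'<\gamma\le\gamma(E)$, and apply Theorem \ref{frame} with fixed $E,\theta,U$.

If $\theta$ is completely resonant, we are in case (II) with $\theta'=0$. Otherwise Lemma \ref{Rfacts} excludes case (II), and $\theta'=\theta$. Either way $R(\alpha,\theta')=R$ and $\|F\|_{\gamma'}\le\delta:=e^{-cq}$. For large $q$, Theorem \ref{crucial} applies to $w/|w(0)|$, with $\theta',\gamma'$ in place of $\theta,\gamma$. Fix one such $q$. Since $U=\hat B*w$ and $\|B\|_{\gamma'}<\infty$, we get $|u(n)|\le Ce^{-\kappa|n|}$. Shnol's theorem completes the proof.
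\end{proof}

\section{Proof of Theorem \ref{main}}

In this section $\theta$ is completely resonant. Part (1) is a case of Theorem \ref{allphases}. For part (2) we need an estimate that is uniform over the eigenfunctions.

\begin{lemma}\label{uniform}
Let $K\subset\{\gamma>2\beta\}$ be compact. There are $c_1>0$ and $n_0$ with the following property. Let $u$ be an $\ell^2$-normalized eigenfunction with eigenvalue in $K$, and let $|n|\ge n_0$. If $\max_{|x|\le c_1|n|}|u(x)|\ge e^{-c_1|n|}$, then $|u(n)|\le e^{-c_1|n|}$.
\end{lemma}
\begin{proof}
Otherwise there is a sequence of counterexamples with $c_1\to0$, $|n|\to\infty$ and $E\to E_*\in K$. Let $m$ maximize $|u(m)|e^{-\sqrt{c_1}|m|}$. The maximum is at least $e^{-2c_1|n|}$, so $m=o(n)$. Move the origin to $m$, rename $\theta+m\alpha$ and $n-m$ as $\theta$ and $n$, and normalize. Then
\begin{equation}\label{counter}
|U(0)|=1,\qquad|U(x)|\le e^{o(1)|x|},\qquad|U(n)|\ge e^{-o(|n|)},
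\end{equation}
and $2\theta=j_0\alpha$ mod $1$ with $j_0=o(n)$.

Let $p/q$ be the last convergent with $q\le100|n|$. Put $\Delta=q\alpha-p$ and $\tau=|n\Delta|/q$. By \eqref{cf},
\begin{equation}\label{tau}
e^{-\beta q-o(q)}\le\tau\le\frac1{100q}.
\end{equation}
For $|n|/3\le|x|\le3|n|$ we have $x\alpha=xp/q+x\Delta/q$ with $\tau/3\le|x\Delta/q|\le3\tau$. So $\|x\alpha\|\ge\tau/3$ for these $x$, and $\|x\alpha\|\ge1/(2q)$ if $q\nmid x$. The integer $k$ of Section 2 has the form $k=j_0-rq$ with $|r|\le2|j_0|/q$. Hence $|k|\le|j_0|=o(n)$, and $2\theta-k\alpha=r\Delta$ mod $1$ with $r\Delta=o(\tau)$.

Fix finite $\gamma',\gamma$ with $2\beta<\gamma'<\gamma\le\gamma(E_*)$, and apply Theorem \ref{frame}. We will find a fixed $\kappa>0$ such that
\begin{equation}\label{goal}
|w(x)|\le\tfrac12\sup_ye^{-\kappa|x-y|}|w(y)|\qquad\text{for }|n|/2\le|x|\le2|n|,
\end{equation}
possibly after a constant change of basis and a shift of one component of $w$ by $k$. Then Lemma \ref{max} gives $|w(x)|\le e^{-c|n|}$ for $|x-n|\le|n|/4$. Since $k=o(n)$ and $U=\hat B*w$, this contradicts \eqref{counter}.

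\smallskip
{\bf Case 1:} $\tau\ge e^{-o(q)}$. For $x$ as in \eqref{goal} we have $|\det(\e(\theta'+x\alpha)-Q)|\ge c\tau^2$. Indeed, the two small divisors are $\|x\alpha\|$ and $\|(x+j_0)\alpha\|$ in case (I), while $\theta'=o(\tau)$ in case (II). Since $F$ is negligible, \eqref{w} implies \eqref{goal}.

\smallskip
{\bf Case 2:} $\tau\le e^{-cq}$. We first bring (I) and (II) to a common form. In case (II) put $k_*=0$ and $t_0=\theta'$. In case (I) put $k_*=k$ and $t_0=r\Delta/2$, and do the following. Let $w_\pm$ be the components of $w$ along complex conjugate unit eigenvectors of $Q$ with eigenvalues $\e(\pm\theta)$. Replace $w(x)$ by $(w_+(x),w_-(x-k))^T$. Multiply the two equations by $\e(t_0-\theta)$ and $\e(\theta-t_0)$, and absorb the exponentially small numbers $\e(\pm t_0)-1$ in the diagonal of $\hat F(0)$.

In both cases we now have $H(t_0)w=0$ and $t_0=o(\tau)$, where
\begin{equation*}
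H(t)(x,y)=(\e(t+x\alpha)-Q)\mathbf 1_{x=y}-\hat F(x-y).
\end{equation*}
The new $Q$ is unipotent, and equals $I$ in case (I). Give the two components at $x$ the positions $x$ and $x-k_*$. Then each scalar entry of $\hat F(x-y)$ is at most $e^{-cq}e^{-\gamma''\rho}$, where $\rho$ is the distance between the two positions and $\gamma'<\gamma''<\gamma$. For real $t$ the symmetry \eqref{reflect} still holds, up to an exchange of the components in case (I).

For small fixed $\kappa$, the norm $\|F\|_\kappa$ is exponentially small in $q$. This gives \eqref{goal} when $q\nmid x$.

Let $t\in\mathbb C$ with $|t|\le1/(4q)$. By \eqref{cf}, $|(\e(t+x\alpha)-Q)^{-1}|\le Cq^2$ for $0<|x|<q$. Eliminate these sites from the equation $H(t)g=0$ by a Neumann series, using the weight $e^{\gamma'\rho}$. With $a=e^{-\gamma'|k_*|}$, the result is
\begin{equation}\label{local}
|f(t)g(0)|\le a^{-1}\sum_{|y|\ge q}e^{-\gamma'|y|}|g(y)|.
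\end{equation}
Here $f$ is a holomorphic $2\times2$ matrix with $|f(t)-(\e(t)-Q)|\le e^{-cq}$, and $\det f(-t)=\overline{\det f(t)}$ for real $t$. In case (I) we also have $|f_{12}|,|f_{21}|\le a$, and $f_{22}(t)=\overline{f_{11}(-t)}$ for real $t$.

Take $t=t_0$ and $g=w$. Since $2|k_*|\le q$ and $|w(0)|\ge e^{-o(q)}$,
\begin{equation}\label{atzero}
|f(t_0)w(0)|/|w(0)|\le a^{-1}e^{-\gamma'q+o(q)}\le ae^{o(q)}.
\end{equation}
We deduce that
\begin{equation}\label{fnorm}
|f(t)|\le e^{o(q)}(a+\tau)\qquad\text{for real }|t|\le3\tau.
\end{equation}
In case (II) this is trivial, as $a=1$. In case (I), \eqref{atzero} shows that one diagonal entry of $f(t_0)$ is at most $ae^{o(q)}$. The derivative $f'$ is bounded by Cauchy's estimate, and the symmetry takes care of the other diagonal entry.

By \eqref{tau} and $\gamma'>2\beta$,
\begin{equation}\label{twobeta}
\frac{a+\tau}{a\tau^2}e^{-\gamma'q}\le\tau^{-2}e^{-\gamma'q}+\tau^{-1}e^{-\gamma'q/2}\le e^{-cq}.
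\end{equation}
So \eqref{atzero} and \eqref{fnorm} give $\det f(t_0)=o(\tau^2)$. On $[-3\tau,3\tau]$ the function $\re\det f$ is even, and its second derivative is $-8\pi^2+o(1)$ by Cauchy's estimate. Since $t_0=o(\tau)$, we obtain $|\det f(t)|\ge\tau^2$ for real $t$ with $\tau/3\le|t|\le3\tau$.

Let $x$ be as in \eqref{goal} with $q\mid x$. Apply \eqref{local} to $t=t_0+x\Delta/q$ and $g=w(x+\cdot)$:
\begin{equation*}
|w(x)|\le e^{o(q)}\frac{a+\tau}{a\tau^2}\sum_{|y|\ge q}e^{-\gamma'|y|}|w(x+y)|.
\end{equation*}
By \eqref{twobeta}, this gives \eqref{goal} for small $\kappa$.
\end{proof}

\begin{proof}[\bf Proof of part (2)]
By part (1), the range of $\mathbf 1_K(L)$ has an orthonormal basis of eigenfunctions $u$. Let $n(u)$ be the least $n\ge n_0$ with $\max_{|x|\le c_1n}|u(x)|\ge e^{-c_1n}$. By Lemma \ref{uniform}, $|u(y)|\le e^{-c_1|y|}$ for all $|y|\ge n(u)$. If $n_0$ is large, half of the mass of $u$ lies in $[-n(u),n(u)]$. By Bessel's inequality, at most $4n+2$ basis elements have $n(u)\le n$.

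Let $|y|\ge\max\{n_0,|x|/c_1\}$. If $n(u)=n+1>|y|$, then $|u(x)|<e^{-c_1n}$ by minimality. Therefore
\begin{equation*}
\sum_u|u(x)u(y)|\le(4|y|+2)e^{-c_1|y|}+\sum_{n\ge|y|}(4n+6)e^{-c_1n}\le Ce^{-c_1|y|/2}.
\end{equation*}
For the other $y$, the trivial bound $1$ suffices.
\end{proof}

We turn to part (3). Let $E$ be of type I, $\gamma=\gamma(E)$, and let $u\ne0$ be a solution tending to zero. We may assume $|U(0)|=1$. Put $\rho=-\limsup|n|^{-1}\ln|u(n)|\ge0$. In view of part (1), the first assertion of (3) follows from
\begin{equation}\label{rho}
\rho\le\gamma-2\beta.
\end{equation}

First, $\rho\le\gamma$. Otherwise $\mathcal U$ is holomorphic and has no zeros on some line $\im z=y$ with $\gamma/2\pi<y<h$. On this line $|A_j\mathcal U|$ is bounded above and below uniformly in $j$, which is impossible since $\LE(E,y)>0$. This settles $\beta=0$.

Now fix $0<b<\beta$, and let $p/q$ run through convergents with $|\Delta|\le e^{-bq}$, where $\Delta=q\alpha-p$. We write $O(\Delta)$ for $\Delta$ times a tame sequence. For instance, $g(\cdot+\Delta)-g=O(\Delta)$ if $g$ is tame. Apply Theorem \ref{frame}. We are in case (II) with $\theta'=0$. Let
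\begin{equation*}
G=Q+F,\qquad M(x)=G(x+(q-1)\alpha)\cdots G(x).
\end{equation*}
Then $\det M=1$ and $M\equiv Q^q$.

\begin{lemma}\label{trace}
We have $|\widehat{\tr M}(q)|\ge e^{-\gamma q-o(q)}$ and $|\xi|\ge e^{-o(q)}$.
\end{lemma}
\begin{proof}
Let $T(x)$ be the trace of $A_q(x)$ computed with the frequency $p/q$. It is real and $1/q$-periodic. Fix $\gamma/2\pi<y_1<y_2<h$. By \eqref{upper},
\begin{equation*}
|\hat T(0)|\le e^{o(q)},\qquad|\hat T(jq)|\le e^{q\LE(E,y_2)-2\pi|j|qy_2+o(q)}.
\end{equation*}
By \eqref{typeI}, the modes $jq$ with $j\ne\pm1$ contribute at most $e^{q\LE(E,y_1)-cq}$ to $T$ on the line $\im z=y_1$. On this line the Lyapunov exponent with frequency $p/q$ is at most $\frac1q\ln(1+\sup|T|)$, and it converges to $\LE(E,y_1)=2\pi y_1-\gamma$. Hence $|\hat T(q)|=|\hat T(-q)|\ge e^{-\gamma q-o(q)}$. By \eqref{conj}, \eqref{sub} and telescoping, $\tr M=\e(-q\theta)T+O(\Delta)$. The $q$-th Fourier coefficient of the error is at most $|\Delta|e^{-\gamma q+o(q)}$. This proves the first bound.

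Let $Y=M-I$. From $M(x+\alpha)G(x)=G(x+\Delta)M(x)$ we get
\begin{equation*}
Y(x+\alpha)Q-QY(x)=F(x+\Delta)Y(x)-Y(x+\alpha)F(x)+O(\Delta).
\end{equation*}
Since $Q$ is unipotent, the map $Z\mapsto\e(l\alpha)ZQ-QZ$ has an inverse of norm at most $Cq^3$ for $0<|l|<q$. For the modes $|l|\ge q$ we use that $Y$ is tame. Thus, if $\gamma'>0$ and $0<\gamma-\gamma'<b$,
\begin{equation*}
\|Y\|_{\gamma'}\le|\hat Y(0)|+\tfrac12\|Y\|_{\gamma'}+e^{-(\gamma-\gamma')q+o(q)}.
\end{equation*}
On the other hand, $\det M=1$ means $\tr Y=-\det Y$. The first bound then gives $2\|Y\|_{\gamma'}^2\ge e^{-(\gamma-\gamma')q-o(q)}$. It follows that $|\hat Y(0)|\ge e^{-(\gamma-\gamma')q/2-o(q)}$. Letting $\gamma'\to\gamma$, we get $|\hat Y(0)|\ge e^{-o(q)}$. Finally $|\hat Y(0)|\le q|\xi|+e^{-cq}$.
\end{proof}

\begin{proof}[\bf Proof of part (3)]
Let $(f,g)^T$ be the distribution with Fourier coefficients $w(n)$. These are bounded by $e^{o(q)}$, and $M(x)(f,g)^T(x)=(f,g)^T(x+\Delta)$. Hence
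\begin{align*}
f(x+\Delta)&=M_{11}(x)f(x)+M_{12}(x)g(x),\\
f(x-\Delta)&=M_{22}(x-\Delta)f(x)-M_{12}(x-\Delta)g(x).
\end{align*}
Since $M_{12}\equiv q\xi$, Lemma \ref{trace} shows that $1/M_{12}$ is tame. So $a(x)=M_{12}(x)/M_{12}(x-\Delta)$ equals $1+O(\Delta)$. Eliminating $g$, we obtain
\begin{equation}\label{scalar}
\Psi f=\big(f(\cdot+\Delta)-2f+f(\cdot-\Delta)\big)+(a-1)\big(f(\cdot-\Delta)-f\big),
\end{equation}
where $\Psi=M_{11}+aM_{22}(\cdot-\Delta)-1-a=\tr M-2+O(\Delta)$ is tame. By Lemma \ref{trace},
\begin{equation}\label{Psilow}
|\hat\Psi(q)|\ge e^{-\gamma q-o(q)}.
\end{equation}

Next we show that $f$ is close to a constant. Let $|n|\le6q$. If $q\nmid n$, then $|w(n)|\le e^{-cq}$ by \eqref{w}. If $q\mid n$, the first row of \eqref{w} and $|\xi|\ge e^{-o(q)}$ give $|\hat g(n)|\le e^{-cq}$. Since $U=\hat B*w$, it follows that
\begin{equation*}
\big|U(jq)-\hat f(jq)\hat B(0)(1,0)^T\big|\le e^{-cq}\qquad\text{for }|j|\le5.
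\end{equation*}
Taking $j=0$ gives $|\hat f(0)|\ge e^{-o(q)}$. As $U(jq)\to0$ for $j\ne0$, we also get $\hat f(jq)=o(|\hat f(0)|)$ for $0<|j|\le5$. After dividing $f$ by $\hat f(0)$, we have
\begin{equation}\label{fconst}
\hat f(0)=1,\qquad\sum_{0<|n|\le5q}|\hat f(n)|=o(1),\qquad\sup_n|\hat f(n)|\le e^{o(q)}.
\end{equation}

Suppose $\rho=0$. The Fourier coefficients of the right side of \eqref{scalar} with $|n|\le2q$ are at most $\Delta^2e^{o(q)}$. Sum over these $n$, and use \eqref{fconst} and the tameness of $\Psi$. This gives
\begin{equation*}
\|\Psi\|_0\le\Delta^2e^{o(q)}+o(1)\|\Psi\|_0+e^{-2\gamma q+o(q)}.
\end{equation*}
Comparing with \eqref{Psilow}, we get $\gamma\ge2b$.

Suppose $\rho>0$. Then $\|(f,g)\|_{\rho'}\le e^{o(q)}$ for every $0<\rho'<\rho$. Using \eqref{w} for $0<|n|<q$, and a larger $\rho'$ for $|n|\ge q$, we see that $\|f-1\|_{\rho'}\le e^{-cq}$. So \eqref{scalar} gives $\|\Psi\|_{\rho'}\le\Delta^2e^{o(q)}$, and \eqref{Psilow} gives $\gamma-\rho'\ge2b$.

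Letting $b\to\beta$ and $\rho'\to\rho$, we obtain \eqref{rho}. In particular, there are no type I eigenvalues with $\gamma(E)<2\beta$.

It remains to exclude absolutely continuous spectrum. Let $\gamma(E)>0$ and let $u\ne0$ be a polynomially bounded solution. By the first statement of Theorem \ref{frame}, for infinitely many $N$ the restriction of $u$ to $[-N,N]$ is an eigenvector of $L|_{[-N,N]}$ up to an error $e^{-cN}$. So $E$ is within $N^{-3}$ of the spectrum of $L|_{[-N,N]}$ for infinitely many $N$. Such energies form a Lebesgue null set by the Borel--Cantelli lemma, and Shnol's theorem finishes the proof.
\end{proof}

\appendix
\section{Proof of Theorem \ref{frame}}

A \emph{run} is a set $\{\e(\varphi+j\alpha):j\in J\}$, where $\varphi\in\R$ and $J$ is an interval of at most $q$ integers. The first lemma is a standard estimate, compare \cite{j99,aj09}.

\begin{lemma}\label{lagrange}
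Consider at most three disjoint runs, whose points have mutual distances at least $e^{-o(q)}$. Then the Lagrange basis polynomials for these nodes are bounded by $e^{o(q)}$ on the unit circle. The same bound holds for the sums of the moduli of their coefficients.
\end{lemma}
\begin{proof}
Fix a small $\varepsilon>0$ and let $|z|=1$. The continuous function $\zeta\mapsto\ln\max\{|z-\zeta|,\varepsilon\}$ has mean $O(\varepsilon)$ on the circle. By unique ergodicity, its sum over a run is $O(\varepsilon q)+o(q)$, uniformly in $z$ and the run. This bounds the numerators.

For the denominators let $z$ be a node. By \eqref{cf}, each run is $c/q$-separated. Apart from the point of each run closest to $z$, removing the cutoff $\varepsilon$ changes the sum by at most $C\sum_{1\le j\le C\varepsilon q}\ln(C\varepsilon q/j)\le C\varepsilon q$. The closest points other than $z$ cost $o(q)$ by assumption. Now let $\varepsilon\to0$. The last statement holds because the degree is at most $3q$.
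\end{proof}

Let $Z=\diag(\e(n\alpha))$, let $\mathcal A$ be the convolution with $\hat A$, and let $S(z)=zZ-\mathcal A$ on $\ell^2(\Z,\mathbb C^2)$. A subscript $m$ on an operator denotes the restriction to $[-m,m]$. The polynomial $P_m(z)=\det S_m(z)$ is monic of degree $4m+2$. Since $A$ is real, the reflection $n\mapsto-n$ shows that $P_m(\bar z)=\overline{P_m(z)}$.

\begin{lemma}\label{minors}
Let $0<\gamma'<\gamma$ and $\varepsilon>0$. For $E$ near $E_*$, $|z|=1$ and all $m$, the blocks of the adjugate matrix satisfy
\begin{equation*}
|\adj S_m(z)(x,y)|\le Ce^{5\varepsilon m}e^{-\gamma'|x-y|}.
\end{equation*}
\end{lemma}
\begin{proof}
The entries are polynomials in $z$, so it is enough to prove the bound for $|z|=e^\varepsilon$. Let $W=\diag(e^{\pm\gamma'n})$ and $J=WZ^{-1}\mathcal AW^{-1}$. Then
\begin{equation*}
J^j(x,y)=e^{\pm\gamma'(x-y)}\e(-jx\alpha)\hat A_j(x-y),
\end{equation*}
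and $|J^j(x,y)|\le Ce^{\varepsilon j/2}e^{-c|x-y|}$ by \eqref{sub}. Hence $X=-\sum_{j\ge1}z^{-j}J^j/j$ satisfies $e^X=1-J/z$ and $|X(x,y)|\le Ce^{-c|x-y|}$. Moreover,
\begin{equation*}
|\tr X_m|\le C\sum_{j\ge1}e^{-\varepsilon j/2}\min\{2m+1,\|j\alpha\|^{-1}\}=o(m).
\end{equation*}
The part of $X$ that connects $[-m,m]$ with its complement has trace norm at most $C$. By Duhamel's formula, $(e^X)_m=e^{X_m}(1+\Gamma)$, where $\Gamma$ has trace norm at most $C$. The norm of $\adj(1+\Gamma)$ is a product of singular values of $1+\Gamma$, so it is at most $e^C$. Also $\adj e^{X_m}=e^{\tr X_m}e^{-X_m}$. Since $WS_m(z)W^{-1}=zZ_m(e^X)_m$, the matrix $W\adj S_m(z)W^{-1}$ has norm at most $Ce^{(4m+1)\varepsilon+o(m)}$. Use both signs in $W$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{frame}]
{\bf Step 1: decay.} Fix $\eta\in(0,\frac1{10})$ and $0<\kappa<\gamma'<\gamma$, and let $m=\lfloor\eta N\rfloor$. By \eqref{U}, $S(z_j)U(j+\cdot)=0$. Restrict this equation to $[-m,m]$ and multiply by the adjugate. Lemma \ref{minors} gives
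\begin{equation}\label{cramer}
|P_m(z_j)|\,|U(n)|\le e^{o(q)}\sum_{|l|\ge m/10}e^{-\gamma'|l|}|U(n+l)|\qquad\text{if }|j-n|\le0.9m.
\end{equation}
Taking $n=0$ and using \eqref{setting}, we get $|P_m(z_j)|\le e^{-cq}$ for $|j|\le0.9m$.

Let $3m\le|n|\le3N$, and consider the three runs
\begin{equation*}
\{z_j:|j|\le0.9m\},\qquad\{z_j:|j-n|\le0.9m\},\qquad\{\bar z_j:|j-n|\le0.9m\}.
\end{equation*}
Their mutual distances are governed by $\|l\alpha\|$ with $0<|l|\le4N$ and by $\|2\theta+l\alpha\|$ with $m\le|l|\le7N$. By \eqref{cf}, \eqref{others} and the choice of $N$, these are at least $1/(4q)$. There are more than $4m+2$ nodes, and $\max_{|z|=1}|P_m|\ge1$. By Lemma \ref{lagrange}, $|P_m|\ge e^{-o(q)}$ at some node, which cannot be in the first run. As $|P_m(\bar z_j)|=|P_m(z_j)|$, \eqref{cramer} yields
\begin{equation*}
|U(n)|\le\tfrac12\sup_ye^{-\kappa|n-y|}|U(y)|\qquad\text{for all }3m\le|n|\le3N.
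\end{equation*}
By Lemma \ref{max} and \eqref{setting}, $|U(n)|\le e^{-\kappa(|n|-3m)+o(q)}$ for $|n|\le3N/2$. Letting $\eta\to0$ and $\kappa\to\gamma$ proves the first statement.

Put $V(x)=\sum_{|n|\le N}U(n)\e(nx)$. By what we have just proved, $V$ is tame. So is $AV-\e(\theta)V(\cdot+\alpha)$. For $|n|\le N/4$, its $n$-th coefficient equals $-\sum_{|l|>N}\hat A(n-l)U(l)$, which is at most $e^{-3\gamma N/4+o(q)}$. Hence this function is negligible. By iteration,
\begin{equation}\label{bloch}
A_jV\equiv\e(j\theta)V(\cdot+j\alpha)\qquad\text{uniformly for }0\le j\le q.
\end{equation}
For a polynomial $\Pi(z)=\sum\Pi_jz^j$ of degree at most $q$ with $\sum|\Pi_j|\le e^{o(q)}$, the matrix $\Pi[A]=\sum\Pi_jA_j$ is tame, and
\begin{equation}\label{filter}
\Pi[A]V\equiv\sum_{|n|\le N}\Pi(z_n)U(n)\e(nx).
\end{equation}

\smallskip
{\bf Step 2: case (I).} Lemma \ref{lagrange} applies to the nodes $z_n,\bar z_n$ with $|n|\le N$. Let $\Pi$ be the basis polynomial of $z_0$. By \eqref{filter} and its analogue for the complex conjugate $\bar V$, we have $\Pi[A]V\equiv U(0)$ and $\Pi[A]\bar V\equiv0$. So the tame row $\Phi=\overline{U(0)}{}^T\Pi[A]$ satisfies $\Phi V\equiv1$ and $\Phi\bar V\equiv0$. The matrix with rows $\Phi,\bar\Phi$ is then an inverse of $(V,\bar V)$ up to a negligible error. Hence the real matrix $B=(\re V,\im V)$ has a tame inverse. Now \eqref{conj} follows from \eqref{bloch} with $j=1$.

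\smallskip
{\bf Step 3: case (II).} Write $\theta=\theta_0+k\alpha/2+\theta'$ with $2\theta_0\in\Z$ and $|\theta'|=\frac12\|2\theta-k\alpha\|$. Let $\sigma=\e(\theta_0)=\pm1$. In this step we allow Fourier series with frequencies in $\Z+k/2$. Since $k=o(q)$, the functions $\e(\pm kx/2)$ are tame.

Either the real or the imaginary part of $\e(kx/2)V$ has a coefficient of norm at least $1/2$ at the frequency $k/2$. Call this part $V_1$. Its frequencies lie in $[-2N,2N]$. Since $\theta'$ is exponentially small, $A_jV_1\equiv\sigma^jV_1(\cdot+j\alpha)$. Apply the argument of \eqref{filter} with the single run $\sigma\e(n\alpha)$, $n\in(\Z+k/2)\cap[-2N,2N]$. We get a tame row $\Phi$, with frequencies in $\Z+k/2$, such that $\Phi V_1\equiv1$. Dividing by $\Phi V_1$ and taking the real part, we may assume that $\Phi$ is real and $\Phi V_1=1$.

The matrix $B_0$ with columns $V_1$ and $(-\Phi_2,\Phi_1)^T$ is real and tame, and $\det B_0=1$. Looking at the first column and the determinant, we find
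\begin{equation*}
\sigma B_0(x+\alpha)^{-1}A(x)B_0(x)\equiv\begin{pmatrix}1&\phi(x)\\0&1\end{pmatrix},
\end{equation*}
where both sides are real and $1$-periodic, and $\phi$ is tame. By \eqref{cf}, the equation $\psi(x+\alpha)-\psi(x)=\sum_{0<|n|\le N}\hat\phi(n)\e(nx)$ has a real tame solution. The remaining nonzero modes of $\phi$ are negligible. With $b=1/\max\{1,|\hat\phi(0)|\}$, the matrix
\begin{equation*}
B(x)=\e(-kx/2)B_0(x)\begin{pmatrix}1&\psi(x)\\0&1\end{pmatrix}\begin{pmatrix}1&0\\0&b\end{pmatrix}
\end{equation*}
is $1$-periodic and satisfies \eqref{conj}, with $\xi=b\hat\phi(0)$ and $\det(Q+F)=1$.

\smallskip
{\bf Step 4: the sequence $w$.} Equation \eqref{w} and the upper bound for $w$ follow from \eqref{U}, \eqref{conj} and \eqref{setting}. In both cases $|\det(\e(\theta'+n\alpha)-Q)|\ge e^{-o(q)}$ for $0<|n|\le N$. So \eqref{w} gives $|w(n)|\le e^{-cq}$ for these $n$. Therefore
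\begin{equation*}
1=|(\hat B*w)(0)|\le e^{o(q)}|w(0)|+e^{-cq},
\end{equation*}
and $|w(0)|\ge e^{-o(q)}$.
\end{proof}

\end{document}
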